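\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\Y}{\mathcal Y}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\Le}{\mathcal L}
\newcommand{\W}{\mathcal W}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Chaotic tunneling for all times]{Chaotic tunneling for all times in the one-dimensional Gross--Pitaevskii equation with multiple well potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Gross--Pitaevskii equation on the line with a trapping potential having $n$ distant wells. Its lowest $n$ modes are known to follow a discrete nonlinear Schr\"odinger equation over long but finite times. We prove that chaotic motions of the discrete equation survive in the partial differential equation for all times. In the Josephson regime, and for most values of the nonlinearity, every horseshoe of the effective system on which the last relative phase rotates contains a subshift of almost full entropy whose orbits are shadowed by exact solutions for all $t\in\R$. For three wells we construct such a horseshoe. We thus obtain an autonomous Gross--Pitaevskii equation with compact invariant sets of positive topological entropy. No non-resonance condition is imposed on the potential. The proof combines a Newton scheme on periodic orbits of increasing period with a selection of the itineraries by the pigeonhole principle.
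\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the dynamics, over infinite times, of the Gross--Pitaevskii equation
\begin{equation}\label{GP}
i\partial_t\psi=H_0\psi+\epsilon N(\psi),\qquad N(\psi)=|\psi|^{2\sigma}\psi,\qquad \|\psi\|_{L^2}=1 .
\end{equation}
Here $\sigma\ge1$ is an integer, $\epsilon>0$, and $H_0=-d^2/dx^2+V$ on $\R$, where $V$ is a trapping potential with $n$ wells. The equation describes a Bose--Einstein condensate in a chain of Josephson junctions.

When the wells are weakly coupled, the lowest $n$ eigenvalues of $H_0$ form a narrow cluster. Let $\Phi_0$ be the span of their eigenfunctions. Bambusi and Sacchetti \cite{BS} proved, in the semiclassical limit, that $\Phi_0$ is deformed into a manifold which is almost invariant for exponentially long times. The dynamics on it is close to that of a discrete nonlinear Schr\"odinger equation, and no non-resonance condition is needed. Other finite time results for two wells are in \cite{MW,GMW}. For two wells the discrete equation is integrable. For three wells it displays chaos \cite{Hen}; see also \cite{Go}.

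One would like to know which motions of the discrete equation are true motions of \eqref{GP}, with no restriction on time. For quasiperiodic motions the tool is KAM theory, which constructs invariant tori of finite or infinite dimension \cite{KP,BGR}. For chaotic motions there is an obstruction of a different kind. A horseshoe of the discrete equation is not a hyperbolic set of \eqref{GP}, because the high modes add infinitely many elliptic directions. Moreover a chaotic signal has continuous spectrum, so it forces every high mode at resonance. One expects the energy to leak slowly into these modes, until the solution leaves the chaotic region.

The known results on chaos in evolution equations reflect this difficulty. Horseshoes have been constructed for damped and forced equations \cite{HM1,Li}, where the high modes are contracted, and for the Euler equation on manifolds of high dimension \cite{TdL}, by means of finite dimensional invariant manifolds. For conservative dispersive equations there are orbits homoclinic to center manifolds \cite{SZ}. The closest results are those of Giuliani, Guardia, Mart\'in and Pasquali \cite{GGMP} on wave, beam and Hartree equations, and of Baldi, Giuliani, Guardia and Haus \cite{BGGH} on the Kirchhoff equation. Their solutions follow a chaotic orbit of a normal form for a long but finite time. We know of no proof of positive entropy for an autonomous nonlinear Schr\"odinger equation.

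We give such a proof for \eqref{GP}. Theorem \ref{T1} states that a horseshoe of the effective system persists for all times, once one discards itineraries in a way which costs very little entropy. The corresponding solutions stay close to $\Phi_0$ for ever in a high Sobolev norm. Theorem \ref{T2} provides the horseshoe for three wells. In that case the sign of the population imbalance between two wells, read at successive turns of a relative phase, runs through a subshift of entropy almost $\log2$.

The main idea is a counting argument. There are exponentially many itineraries of length $T$. On the other hand, a solution of period $T$ is described up to an error $T^{-A}$ by at most $T^{1/2}$ modes, however large $A$ is. Hence a family of itineraries with almost all the entropy shares the same initial state, high modes included, up to an error $T^{-A}$. These periodic solutions can be concatenated in any order, the result can be corrected by Newton's method, and the procedure can be repeated. We never need to compute or to control the action of a given itinerary on the high modes.

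The analytic tools have well known origins. The use of Newton's method and of spectral gaps to construct periodic solutions is due to Craig and Wayne \cite{CW} and Bourgain \cite{Bo}. Resonances are excluded by monotonicity of eigenvalues, as in Wegner's estimate \cite{We} and in \cite{BB}. Nested families of words are classical in symbolic dynamics \cite{Gr}.

Section \ref{S2} contains the statements and Section \ref{S3} their proofs. The facts we need about $H_0$ are proved in the Appendix.

\section{Main results}\label{S2}

\subsection{Linear theory}

We take $\hbar=1$, and we make the coupling weak by taking the distance $L$ between the wells large.

\begin{hypothesis}\label{H1}
Let $n\ge3$. The potential is
\[
V(x)=V_\infty+\sum_{j=1}^nV_0(x-x_j)+W(x/L),\qquad x_1=0,\quad x_{j+1}=x_j+L+d_j ,
\]
where the real numbers $d_j$ are fixed and:
\begin{itemize}
\item[i.] $V_0\in C_c^\infty(\R)$ is even, nonpositive and not identically zero, and $V_\infty=1-\min V_0$;
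\item[ii.] $W\in C^\infty(\R)$ is nonnegative, vanishes on $[-n-1,n+1]$, and equals $|x|^m$ for large $|x|$, with $m>2$.
\end{itemize}
\end{hypothesis}

Let $\varphi>0$ be the normalized ground state of $-d^2/dx^2+V_0$, and $-\beta^2$ its eigenvalue. We set
\[
\Omega=V_\infty-\beta^2,\qquad \kappa_j=e^{-\beta d_j},\qquad g=\int\varphi^{2\sigma+2}dx,\qquad \alpha=\frac12+\frac1m<1 .
\]
For $s\in\Z$ let $\X^s$ be the space with norm $\|f\|_s=\|H_0^{s/2}f\|_{L^2}$.

\begin{lemma}\label{L1}
For large $L$ the following statements hold, with positive constants independent of $L$.
\begin{itemize}
\item[i.] $H_0$ has exactly $n$ eigenvalues below $\Omega+c$. The corresponding space $\Phi_0$ has a real orthonormal basis with $\|\varphi_j-\varphi(\cdot-x_j)\|_1\to0$ as $L\to\infty$. With $b=b_0e^{-\beta L}$ one has
\[
\langle(H_0-\Omega)\varphi_j,\varphi_{j+1}\rangle=-b\kappa_j+o(b),
\]
and the entries $\langle(H_0-\Omega)\varphi_i,\varphi_j\rangle$ with $|i-j|\ne1$ are $o(b)$.
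\item[ii.] For $\lambda\ge1$ there are at most $CL\lambda^\alpha$ eigenvalues below $\lambda$.
\item[iii.] $\|f\|_{L^\infty}\le C\|f\|_1$, and for integer $s\ge0$
\[
\|f_1f_2\|_s\le C_s\big(\|f_1\|_s\|f_2\|_{L^\infty}+\|f_1\|_{L^\infty}\|f_2\|_s\big).
\]
\end{itemize}
\end{lemma}

These are the only properties of $V$ that we shall use. We denote by $\Pi$ the orthogonal projector on $\Phi_0$, and we set $\Pi_c=1-\Pi$ and $\psi_j=\langle\psi,\varphi_j\rangle$.

\subsection{The nonlinear system: the effective equation}

At leading order, the restriction of \eqref{GP} to $\Phi_0$ is the discrete equation
\[
i\dot\psi_j=\Omega\psi_j-b(\kappa_j\psi_{j+1}+\kappa_{j-1}\psi_{j-1})+\epsilon g|\psi_j|^{2\sigma}\psi_j,\qquad \psi_0=\psi_{n+1}=0 .
\]
We work in the Josephson regime, in which $\epsilon/b$ is large and the wells are almost equally populated. Given a small $\rho_0>0$, we parametrize the nonlinearity by $p\in[1,2]$:
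\begin{equation}\label{eps}
\epsilon=\frac{2n^{\sigma-2}}{\sigma g}\,\frac b{\rho^2},\qquad \rho=\rho_0p .
\end{equation}
We write $\psi_j=|\psi_j|e^{-i\vartheta_j}$ and define, for $1\le j\le n-1$,
\begin{equation}\label{yq}
q_j=\vartheta_j-\vartheta_{j+1},\qquad |\psi_1|^2+\dots+|\psi_j|^2=\frac jn+\rho y_j .
\end{equation}
As $\rho\to0$, and after a rescaling of time, the discrete equation becomes the chain of rotors with Hamiltonian
\begin{equation}\label{K0}
\K_0(y,q)=\frac12\sum_{j=1}^n(y_j-y_{j-1})^2-\sum_{j=1}^{n-1}\kappa_j\cos q_j,\qquad y_0=y_n=0 .
\end{equation}

Fix an energy $E$ and an integer $\ell\ge1$. On the part of the level $\K_0=E$ where $\dot q_{n-1}>0$ we can use
\[
\theta=q_{n-1}/(2\pi\ell)
\]
as time, $q_{n-1}$ being lifted to $\R$. The variables $\xi=(y_j,q_j)_{j\le n-2}$ then solve a Hamiltonian system which is $1$-periodic in $\theta$.

\begin{definition}\label{D1}
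A \emph{horseshoe} of $\K_0$ with $M\ge2$ symbols is a compact hyperbolic invariant set of the time one map of this system, for some $E$ and $\ell$, on which the map is conjugate to the full shift on $\{1,\dots,M\}^\Z$. Its orbits are required to stay in a compact subset of $\{\dot q_{n-1}>0\}$. We denote by $\xi^0_w(\theta)$ the orbit with code $w$.
\end{definition}

\subsection{The nonlinear system: persistence of horseshoes}

A subshift is a closed shift invariant set of codes. Its entropy $h_{\rm top}$ is the exponential growth rate of the number of words which occur in it.

\begin{theorem}\label{T1}
Assume Hypothesis \ref{H1}, and assume that $\K_0$ has a horseshoe with $M$ symbols. Fix an integer $s\ge1$ and $\delta>0$. For every small enough $\rho_0$ there are $L_0$ and $C$ such that, for $L\ge L_0$, there is a set $\mathcal P\subset[1,2]$ of measure at least $1-Cb^6$ with the following property.

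Let $\epsilon$ be given by \eqref{eps} with $p\in\mathcal P$. Then there is a subshift $\Sigma\subset\{1,\dots,M\}^\Z$ with
\[
h_{\rm top}(\Sigma)\ge\log M-Cb^{1/4},
\]
and for every $w\in\Sigma$ there is a global solution $\psi^w$ of \eqref{GP} such that, for all $t\in\R$:
\begin{itemize}
\item[i.] $\|\Pi_c\psi^w(t)\|_s\le Cb$;
\item[ii.] $\theta(0)=0$ and $C^{-1}b\le\dot\theta(t)\le Cb$;
\item[iii.] the point $(y(t),q(t))$ is within $\delta$ of the point of the horseshoe orbit with code $w$ which has the same value of $\theta$.
\end{itemize}
All these solutions have the same energy.
\end{theorem}

\begin{corollary}\label{C1}
Under the assumptions of Theorem \ref{T1}, for $\rho_0$ small, $L$ large and $p\in\mathcal P$, the flow of \eqref{GP} has a compact invariant set in $\X^s$ with topological entropy at least $b/C$. In particular it has an ergodic invariant probability measure of positive entropy.
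\end{corollary}

\begin{remark}
Multiplying $\psi$ by a constant changes $\epsilon$. So, for each of these potentials and for \emph{every} $\epsilon>0$, the equation has positive entropy for a set of values of $\|\psi\|_{L^2}$ of positive measure.
\end{remark}

\begin{remark}
The subshift $\Sigma$ depends on $p$ and is not explicit. We do not claim that all codes are realized, and the resonant forcing described in the Introduction suggests that they are not. The assumption $m>2$ provides large gaps in the spectrum of $H_0$; harmonic traps are not covered.
\end{remark}

\subsection{The triple well potential}

For three wells the assumption on $\K_0$ can be verified, and the result is unconditional.

\begin{theorem}\label{T2}
Let $n=3$ and $d_1=0$, and fix $d_2$ large enough. Then $\K_0$ has a horseshoe with two symbols $\pm1$, so that Theorem \ref{T1} and Corollary \ref{C1} apply. If $\delta$ is small and $t_j$ is the time at which $\theta=j$, then the solution with code $w\in\Sigma$ satisfies
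\begin{equation}\label{sign}
w_j\left(|\psi_1(t_j)|^2-|\psi_2(t_j)|^2\right)\ge\rho_0\qquad\text{for all }j\in\Z .
\end{equation}
\end{theorem}

A subshift on two symbols with positive entropy has an interpolating set of positive density, that is, a set of indices on which its codes take all possible sequences of values \cite[Ch.~8]{Wei}. Thus there is a set of indices $j$ of positive density on which one can prescribe at will which of the first two wells is the more populated.

\section{Proof of the main results}\label{S3}

The constants are chosen in the following order. First we set
\begin{equation}\label{const}
k=\lceil315/(1-\alpha)\rceil,\qquad S=\max\{2k+2,s+1\},\qquad A=6(S+100).
\end{equation}
Then we take $\delta$ small, then $\rho_0$ small, and finally $L$ large. We denote by $K$ constants independent of $\delta$, $\rho_0$ and $L$, and by $C$ constants which may depend on $\rho_0$ but not on $L$. No constant depends on $p$, on the codes, or on the step of the iteration. It is enough to prove statement iii.\ of Theorem \ref{T1} with $K\delta$ in place of $\delta$.

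\subsection{Hamiltonian formalism}

Let $\mathcal E=\langle H_0\psi,\psi\rangle+\frac\epsilon{\sigma+1}\int|\psi|^{2\sigma+2}dx$ be the energy. We complete the coordinates \eqref{yq} by writing
\[
\Pi_c\psi=\sqrt\rho\,e^{-i\vartheta_n}\zeta .
\]
The pairs $(\|\psi\|^2_{L^2},\vartheta_n)$ and $(\rho y_j,q_j)$, together with $\sqrt\rho\,\zeta$, are canonical variables, and $\mathcal E$ does not depend on $\vartheta_n$. On the unit sphere one has $|\psi_n|^2=1/n-\rho y_{n-1}-\rho\|\zeta\|_0^2$. Set
\[
\mu=\frac{2b}{n\rho_0},\qquad \omega=\frac\mu p,\qquad \Lambda=(H_0-\Omega)\big|_{\Phi_0^\perp}\ge c .
\]
In the time $\omega t$, the variables $(y,q,\zeta)$ evolve with Hamiltonian
\[
\K=\frac n{2b}\Big(\mathcal E-\Omega-\frac{\epsilon gn^{-\sigma}}{\sigma+1}\Big)=\fe+\K_1(y,q,\fm(\zeta);p),\qquad \fe=\frac p\mu\langle\Lambda\zeta,\zeta\rangle .
\]
Here $\fm(\zeta)$ is a finite list of polynomials vanishing at $0$. It consists of $\|\zeta\|_0^2$ and of the real and imaginary parts of the integrals of those monomials of degree $2\sigma+2$ in $\varphi_1,\dots,\varphi_n,\zeta,\bar\zeta$ which contain $\zeta$ or $\bar\zeta$. By Lemma \ref{L1}.iii, the gradients $\nabla\fm_i$ are polynomial maps of $\X^{s'}$ to itself for every $s'\ge1$, with bounds independent of $L$.

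The function $\K_1$ is analytic in all its arguments, with domain and bounds independent of $L$. At $\fm=0$ we expand in $\rho$, using Lemma \ref{L1}.i and \eqref{eps}. The on-site terms linear in $\rho$ cancel, since the total population is fixed, and we obtain
\[
\K_1(y,q,0;p)=\K_0(y,q)+O(\rho_0)+o(1),\qquad L\to\infty .
\]
This holds for $(y,q)$ in a fixed bounded complex domain and $p$ in a fixed complex neighborhood of $[1,2]$.

Near the orbits of the horseshoe we solve $\K=E$ for $y_{n-1}$, and we write the solution as
\[
-2\pi\ell\,y_{n-1}=\Y(\theta,\xi,\fe,\fm;p).
\]
Let $\Y_0(\theta,\xi,\fe)$ be obtained in the same way from $\K_0+\fe=E$, and let $h_0=\Y_0(\theta,\xi,0)$. Then $\Y$ is analytic uniformly in $L$, and for large $L$
\begin{equation}\label{close}
|\Y(\theta,\xi,\fe,0;p)-\Y_0(\theta,\xi,\fe)|\le K\rho_0
\end{equation}
on a complex domain independent of $\rho_0$. Moreover $\partial_\fe\Y_0\ge1/K$ on the horseshoe.

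By the classical isoenergetic reduction, $U=(\xi,\zeta)$ evolves in the time $\theta$ with Hamiltonian $h=\Y(\theta,\xi,\fe(\zeta),\fm(\zeta);p)$, and
\begin{equation}\label{time}
\omega\,\frac{dt}{d\theta}=a,\qquad a:=\partial_\fe\Y .
\end{equation}
Conversely, a solution of the reduced system gives a solution of \eqref{GP}, since $t$ and $\vartheta_n$ are recovered by quadratures.

We write tangent vectors as $Z=(Z_1,Z_2)\in\R^{2n-4}\times\Phi_0^\perp$, and we use the real scalar product with norm $|Z|^2=|Z_1|^2+2\|Z_2\|_0^2$. The reduced system is then
\begin{equation}\label{red}
\F(U;p):=\nabla h(\theta,U;p)-\J U'=0,\qquad \J(y,q,\zeta)=(q,-y,i\zeta),
\end{equation}
where the prime denotes $\partial_\theta$.

\subsection{Framework and notations}

We use two standard consequences of hyperbolicity \cite{Pa}.

\begin{itemize}
\item[(h1)] If the code $w$ is $T$-periodic, the operator $\nabla^2h_0(\theta,\xi_w^0)-\J\partial_\theta$ is invertible on $T$-periodic functions. Its inverse is bounded on $L^2$ and on each $C^j$, uniformly in $w$ and $T$, because its Green kernel decays exponentially.
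\item[(h2)] If two codes agree on $[j-l,j+l]$, the distance between their orbits on $[j,j+1]$ tends to zero as $l\to\infty$, uniformly in the codes.
\end{itemize}

We identify a word of length $T$ with the periodic code which it generates. The periods will be
\[
T_0=\lceil1/\mu\rceil,\qquad T_{r+1}=T_r^3 .
\]
Note that $L\le C\log T_0$. Let $P_T$ be the spectral projector of $H_0$ on $[0,T^{1/2}]$. By Lemma \ref{L1}.ii, for $T\ge T_0$ the space of the vectors $Z$ with $Z_2=P_TZ_2$ has real dimension at most $T^{1/2}$.

We denote by $\F_T=P_T\F$ the Galerkin truncation of \eqref{red} to this space; here $P_T$ acts as the identity on $\xi$. The truncated system is the reduction of
\begin{equation}\label{Gal}
i\partial_t\psi=H_0\psi+\epsilon P_TN(\psi),\qquad \psi=P_T\psi .
\end{equation}

\begin{definition}
Let $w$ be a word of length $T$ and $I\subset[1,2]$ an interval. Consider a family $U(\theta;p)=(\xi,\zeta)$, $p\in I$, which is continuous and $T$-periodic in $\theta$, of class $C^1$ in $p$, and satisfies $\zeta=P_T\zeta$. It is \emph{admissible}, with code $w$, if
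\begin{equation}\label{adm}
|\xi-\xi_w^0|+|\partial_p\xi|\le\delta,\qquad \|\zeta\|_S+\|\partial_p\zeta\|_S\le C_*\mu .
\end{equation}
\end{definition}

The constant $C_*$ is fixed in Lemma \ref{L2}. The angles in $\xi$ are taken modulo $2\pi$.

Along an admissible family, $\fe$, $\fm$ and their $p$-derivatives are $O(\mu)$. The linearization of $\F_T$ is the self-adjoint operator on $L^2(\R/T\Z)$, with domain $H^1$, given by
\begin{equation}\label{lin}
\Le=\frac{pa}\mu\Lambda+B_0+B_1-\J\partial_\theta,\qquad B_0=P_T\sum_i\partial_{\fm_i}\Y\;d\nabla\fm_i(\zeta).
\end{equation}
The operators $\Lambda$ and $B_0$ act on $Z_2$ only. The operator $B_1$ collects the second derivatives of $\Y$. It depends on $Z_2$ only through the scalar products of $Z_2$ with $(p/\mu)\Lambda\zeta$ and with the $\nabla\fm_i(\zeta)$, and these vectors are bounded in $\X^{S-2}$. By \eqref{adm},
\begin{equation}\label{B}
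\|B_0\|+\|B_1\|+\|\partial_pB_0\|+\|\partial_pB_1\|\le C .
\end{equation}
If $T\ge T_1$, then $1/\mu\le T^{1/3}$, and so
\begin{equation}\label{size}
\|\Le+\J\partial_\theta\|\le CT^{5/6}.
\end{equation}

\subsection{First approximation}

\begin{lemma}\label{L2}
There is $C_*$ such that for every word $w$ of length $T_0$ there is a family $U_w$, $p\in[1,2]$, which is admissible with $\delta/2$ and $C_*/2$ in place of $\delta$ and $C_*$. It is smooth in $p$, each of its $p$-derivatives is bounded uniformly in $w$ and $L$, and
\[
\|\F(U_w;p)\|_{L^2(0,T_0)}\le T_0^{-A}.
\]
\end{lemma}

\begin{proof}
Put $\xi=\xi_w^0+\tilde\xi$ and $\zeta=\mu v$, so that $\fe=\mu p\langle\Lambda v,v\rangle$. The equation for $\zeta$ becomes
\begin{equation}\label{v}
v=(pa)^{-1}\Lambda^{-1}\Big(i\mu v'-\sum_i\partial_{\fm_i}\Y\;\nabla\fm_i(\mu v)\Big).
\end{equation}
Fix an even smooth function $\chi$, with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. In \eqref{v} we replace $v'$ by $\chi(i\mu^{1/2}\partial_\theta)v'$. The operator $\mu\chi(i\mu^{1/2}\partial_\theta)\partial_\theta$ is the convolution with a kernel of $L^1$ norm $O(\mu^{1/2})$. We also write the equation for $\tilde\xi$ in fixed point form, by inverting the operator in (h1).

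Fix large integers $k'$ and $s'$, depending only on $A$ and $S$. We work with $T_0$-periodic functions $\tilde\xi\in C^{k'}$ and $v\in C^{k'}(\X^{s'})$. By \eqref{close}, a set of the form $\|\tilde\xi\|\le K\rho_0$, $\|v\|\le C$ is mapped to itself. On this set the first map has Lipschitz constants $K\rho_0$ in $\tilde\xi$ and $C\mu$ in $v$. The second has Lipschitz constants $C$ in $\tilde\xi$ and $C\mu^{1/2}$ in $v$. So the pair is a contraction for the norm $\|\tilde\xi\|+\mu^{1/2}\|v\|$.

After complexifying the real coordinates, the same estimates hold for $p$ in a fixed complex neighborhood of $[1,2]$. The fixed point is therefore analytic in $p$, and Cauchy's inequality gives the bounds on the $p$-derivatives.

The modification of $v'$ causes an error $O(\mu^{(k'-1)/2})$ in \eqref{red}. Replacing $v$ by $P_{T_0}v$ causes a further error $O(T_0^{-(s'-S)/4})$. Both errors are uniform in $\theta$, and the Lemma follows if $k'$ and $s'$ are large.
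\end{proof}

We call \emph{basic} a word of length $T_0$ whose first and last $\lfloor T_0^{1/2}\rfloor$ letters are equal to $1$. Let $w$ be a concatenation of basic words. We denote by $U_w^{\rm b}$ the function, in general discontinuous, obtained by juxtaposing the corresponding families of Lemma \ref{L2}. By (h2), $U^{\rm b}_w$ satisfies \eqref{adm} with $3\delta/4$ and $C_*/2$.

\subsection{Measure of the resonances}

Increasing $p$ speeds up all the high modes with respect to the clock $\theta$. This is what replaces a non-resonance condition.

\begin{lemma}\label{L3}
Let $U$ be an admissible family on $I$, with period $T\ge T_1$. The set of the $p\in I$ for which $\Le$ has an eigenvalue in $[-T^{-30},T^{-30}]$ has measure at most $T^{-27}$.
\end{lemma}

\begin{proof}
Let $\Le Z=\lambda Z$ with $\|Z\|=1$ and $|\lambda|<\delta$. The first component of this equation is
\[
(\partial_\xi^2\Y-\J\partial_\theta-\lambda)Z_1=O(|Z_2|).
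\]
By \eqref{close} and \eqref{adm}, the operator on the left differs from the one in (h1) by at most $K(\delta+\rho_0)+C\mu$. Hence $\|Z_1\|\le C\|Z_2\|$, and so $\|Z_2\|\ge1/C$.

For the same reason, the total derivative of $a$ along the family satisfies $|da/dp|\le K(\delta+\rho_0)+C\mu$, while $a\ge1/K$. Thus $d(pa)/dp\ge1/K$. From \eqref{lin} and \eqref{B} we get
\[
\langle\partial_p\Le\,Z,Z\rangle\ge\frac1{C\mu}-C\ge1 .
\]

Label the eigenvalues of $\Le$ in increasing order, as continuous functions of $p$. They are Lipschitz, and by the last inequality each of them increases with speed at least $1$ while it lies in $(-\delta,\delta)$. So each of them lies in $[-T^{-30},T^{-30}]$ for a set of $p$ of measure at most $2T^{-30}$.

By \eqref{size}, each eigenvalue stays within $CT^{5/6}$ of the corresponding eigenvalue of $-\J\partial_\theta$. The latter are the numbers $2\pi j/T$, $j\in\Z$, with multiplicity at most $T^{1/2}$. Hence at most $CT^{1/2+1+5/6}\le T^3/2$ eigenvalues can enter the interval.
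\end{proof}

\subsection{Estimate of the high modes}

We show that a non-resonant periodic solution of the truncated system solves the complete system up to an error smaller than any power of $T$.

\begin{lemma}\label{L4}
Let $U$ be a member of an admissible family of period $T\ge T_1$. Assume that $\F_T(U;p)=0$ and that $\|\Le^{-1}\|_{L^2\to L^2}\le T^{32}$. Then
\[
\|\F(U;p)\|_{L^2(0,T)}\le T^{-A}.
\]
\end{lemma}

\begin{proof}
We return to the time $t$. The corresponding solution $\psi$ of \eqref{Gal} satisfies $\psi(t+T')=e^{i\phi}\psi(t)$ for some real $\phi$ and some $T'\le CT/\mu\le T^2$. It is bounded in $\X^S$. By the equation, $\partial_t^j\psi$ is bounded in $\X^{S-2j}$ for $j\le k$.

We work with functions having this same periodicity up to the phase $\phi$. Let $\|\cdot\|$ be the norm of $L^2((0,T')\times\R)$. Put $D=i\partial_t$, and let $E_Y$ be the Fourier multiplier which keeps the time frequencies whose modulus is in $Y$. Define
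\[
\nu(\tau)=\|E_{(\tau,\infty)}\psi\|,\qquad B=\epsilon P_T\,dN(\psi).
\]
The operator $B$ is bounded, and it is real linear. Its coefficients have $k$ time derivatives bounded in $L^\infty$, so they differ by $O(\gamma^{-k})$ from functions with frequencies at most $\gamma/2$. Therefore
\begin{equation}\label{off}
\|E_YBE_{Y'}\|\le C\gamma^{-k}\qquad\text{if }\operatorname{dist}(Y,Y')\ge\gamma .
\end{equation}
In Steps 1--3 we prove that
\begin{equation}\label{rec}
\nu\big((16\sigma+8)\tau\big)\le T^{-1}\nu(\tau)\qquad\text{for }\tau\ge T^{1/8}.
\end{equation}
We write $\nu=\nu(\tau)$.

\smallskip
\emph{Step 1: a linear equation.} Let $f=(1-\chi(D/\tau))\psi$. Then $\|f\|\le\nu$ and $\|f\|_{L^\infty}\le C\tau^{-k}$. Moreover
\[
N(\psi)=N(\psi-f)+dN(\psi)f+O(|f|^2).
\]
Since $N$ is a polynomial, $N(\psi-f)$ has frequencies at most $\tau_1=(4\sigma+2)\tau$. So \eqref{Gal} gives
\begin{equation}\label{f}
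\|E_{(\tau_1,\infty)}(D-H_0-B)f\|\le C\tau^{-k}\nu .
\end{equation}

\smallskip
\emph{Step 2: crossing a spectral gap.} By Lemma \ref{L1}.ii, the interval $[2\tau_1,4\tau_1]$ contains an interval free of eigenvalues of $H_0$, with center $\tau_*$ and half length $(k+1)\gamma$, where
\[
\gamma\ge\frac{\tau^{1-\alpha}}{CL}\ge T^{(1-\alpha)/9}.
\]
Let $Y_j=[\tau_*-j\gamma,\tau_*+j\gamma]$. For $j\le k$, the inverse of $D-H_0$ on the range of $E_{Y_j}$ has norm at most $1/\gamma$. By \eqref{off} and \eqref{f},
\[
\|E_{Y_j}f\|\le C\gamma^{-1}\big(\|E_{Y_{j+1}}f\|+\gamma^{-k}\nu\big).
\]
Iterating $k$ times we obtain $\|E_{Y_1}f\|\le C\gamma^{-k}\nu$.

Set $E_+=E_{(\tau_*,\infty)}$, $E_-=1-E_+$ and $f_+=E_+f=E_+\psi$. One has
\[
(D-H_0-B)f_+=E_+(D-H_0-B)f+E_+BE_-f-E_-BE_+f .
\]
In the last two terms we split $f$ into $E_{Y_1}f$, which is small, and the rest, to which \eqref{off} applies. This gives
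\begin{equation}\label{f+}
\|(D-H_0-B)f_+\|\le C\gamma^{-k}\nu .
\end{equation}

\smallskip
\emph{Step 3: use of the non-resonance.} By duality $B$ is bounded on $\X^{-j}$ for $0\le j\le S$. Since $f_+$ has frequencies larger than $\tau_*\ge\gamma$, \eqref{f+} implies
\[
\|f_+\|_{L^2\X^{-j-2}}\le\gamma^{-1}\|Df_+\|_{L^2\X^{-j-2}}\le C\gamma^{-1}\big(\|f_+\|_{L^2\X^{-j}}+\gamma^{-k}\nu\big).
\]
Iterating again,
\begin{equation}\label{neg}
\|f_+\|_{L^2\X^{-2k}}\le C\gamma^{-k}\nu .
\end{equation}
In particular $\|\Pi f_+\|\le C\gamma^{-k}\nu$.

Let $Z=(0,Z_2)$ with $Z_2=e^{i\vartheta_n}\Pi_cf_+$. As a function of $\theta$ it is $T$-periodic. The $\zeta$ component of $\nabla h$ equals
\begin{equation}\label{grad}
\frac a\omega\Big[(H_0-\dot\vartheta_n)\zeta+\epsilon\rho^{-1/2}\Pi_cN(e^{i\vartheta_n}\psi)\Big].
\end{equation}
The operator $(pa/\mu)\Lambda+B_0$ is obtained by differentiating \eqref{grad} in $\zeta$, with $a$, $\dot\vartheta_n$ and the $\psi_j$ frozen, and applying $P_T$. In view of \eqref{time}, it follows that
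\[
\Le Z=B_1Z+\Big(0,\ \frac a\omega\,e^{i\vartheta_n}\Pi_c(H_0+B-D)\Pi_cf_+\Big).
\]
The first term is controlled by \eqref{neg}, because $S-2\ge2k$. The second is controlled by \eqref{f+} and by the bound on $\Pi f_+$. Inverting $\Le$, we find
\[
\nu(\tau_*)=\|f_+\|\le CT^{32}\mu^{-1}\gamma^{-k}\nu\le T^{-1}\nu ,
\]
since $\gamma^k\ge T^{35}$ by \eqref{const}. This proves \eqref{rec}.

\smallskip
\emph{Step 4: from time frequencies to modes.} We iterate \eqref{rec}, starting from $\tau=T^{1/8}$ and $\nu\le CT$. This gives $\nu(T^{1/4})\le C_jT^{-j}$ for every $j$. By interpolation with $\|D^2\psi\|\le CT$, the same bounds hold for $\|E_{(T^{1/4},\infty)}D\psi\|$. As $\psi=P_T\psi$, we deduce that for every $j\ge0$
\[
\|D\psi\|_{L^2\X^j}\le T^{1/4}\|\psi\|_{L^2\X^j}+C_j .
\]
By Lemma \ref{L1}.iii one has $\|N(\psi)\|_j\le C_j\|\psi\|_j$. So \eqref{Gal} yields
\[
\|\psi\|_{L^2\X^{j+2}}\le C_jT^{1/4}\|\psi\|_{L^2\X^j}+C_j ,
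\]
and by induction $\|N(\psi)\|_{L^2\X^{2j}}\le C_jT^{1+j/4}$. Consequently
\[
\|(1-P_T)N(\psi)\|\le T^{-j/2}\|N(\psi)\|_{L^2\X^{2j}}\le C_jT^{1-j/4}.
\]
By \eqref{grad}, $\F(U;p)$ is a bounded multiple of $(1-P_T)N(\psi)$. We conclude by taking $j$ large.
\end{proof}

\subsection{Selection of the itineraries}

\begin{lemma}\label{L5}
Let $T\ge T_0$ and let $I$ be an interval of length $T^{-75}$. Consider a finite family of smooth maps $G_w$ from $I$ to a Euclidean space of dimension at most $T^{1/2}$, such that
\[
|\partial_p^lG_w|\le C_lT^{73l}\qquad\text{for all }l\ge0 .
\]
Then there is a subfamily, containing at least a fraction $\exp(-T^{3/4})$ of the indices, any two members of which differ by at most $T^{-A}$ on $I$.
\end{lemma}

\begin{proof}
Fix $A$ equally spaced points of $I$. Classify the maps according to the values of their coordinates at these points, rounded to precision $T^{-A-1}$. The number of classes is at most $(CT^{A+1})^{AT^{1/2}}\le\exp(T^{3/4})$. By Lagrange interpolation, two maps in the same class differ on $I$ by at most
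\[
CT^{1/4}T^{-A-1}+C|I|^AT^{73A}\le T^{-A}.
\]
We take the largest class.
\end{proof}

We shall apply the Lemma to the initial values $G_w(p)=U_w(0;p)$. All our words are concatenations of basic words. So the components $\xi_w(0;p)$ lie in a fixed small ball, and we may regard the angles as real numbers.

\subsection{Quantitative estimates}

For a function $Z(\theta;p)$ set
\[
\tn Z=\sup_{\theta,p}\Big(|Z_1|+|\partial_pZ_1|+\mu^{-1}\|Z_2\|_S+\mu^{-1}\|\partial_pZ_2\|_S\Big).
\]

\begin{definition}
Let $I$ be an interval of length $T_r^{-75}$. A \emph{stage of order $r$} on $I$ is a nonempty set $\W$ of words of length $T_r$, which are concatenations of basic words, together with admissible families $U_w$, $w\in\W$. These are of class $H^1$ in $\theta$ and smooth in $p$, and for $p\in I$ they satisfy:
\begin{itemize}
\item[(a)] $\|\F(U_w;p)\|_{L^2(0,T_r)}\le T_r^{-A}$;
\item[(b)] $\sup_\theta|\partial_p^lU_w|\le C_lT_r^{73l}$ for $l\ge1$;
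\item[(c)] $|U_w(0;p)-U_{w'}(0;p)|\le T_r^{-A}$ for $w,w'\in\W$;
\item[(d)] $\tn{U_w-U_w^{\rm b}}\le2\sum_{j=1}^rT_j^{-1}$.
\end{itemize}
\end{definition}

By Lemmas \ref{L2} and \ref{L5}, every subinterval of $[1,2]$ of length $T_0^{-75}$ carries a stage of order $0$ with
\begin{equation}\label{count0}
\#\W\ge M^{T_0-2T_0^{1/2}}\exp(-T_0^{3/4}).
\end{equation}

\begin{lemma}[Iterative Lemma]\label{L6}
Consider a stage $\W$ of order $r$ on $I$, and let $T=T_{r+1}$. Divide $I$ into intervals of length $T^{-75}$. Except for a fraction at most $2T^{-2}$ of them, each of these intervals carries a stage $\W'$ of order $r+1$. Its words are concatenations of words of $\W$, and
\begin{equation}\label{count}
\#\W'\ge\tfrac12\exp(-T^{3/4})\,(\#\W)^{T_r^2}.
\end{equation}
\end{lemma}

\begin{proof}
We begin with a remark. Let $Z=P_TZ$ be defined for $p$ in an interval of length at least $T^{-75}$. Then
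\begin{equation}\label{interp}
\sup|Z|\le T^{34-A/3},\quad \sup|\partial_p^2Z|\le CT^{146}\quad\Longrightarrow\quad\tn Z\le T^{-1}.
\end{equation}
Indeed, by Landau's inequality and \eqref{const},
\[
\sup|\partial_pZ|\le CT^{75}\sup|Z|+C\big(\sup|Z|\,\sup|\partial_p^2Z|\big)^{1/2}\le CT^{-S-10},
\]
while $\mu^{-1}\|\cdot\|_S\le T^S\|\cdot\|_0$ on the range of $P_T$.

\smallskip
\emph{Step 1: gluing.} Fix $w_*\in\W$. To each $U_w$, $w\in\W$, add the vector $U_{w_*}(0;p)-U_w(0;p)$, which does not depend on $\theta$. The resulting curves all begin and end at the same point. So, for every concatenation $w$ of $T_r^2$ words of $\W$, their juxtaposition is a $T$-periodic curve $\tilde U_w$ of class $H^1$.

By (b), (c) and \eqref{interp}, the added vectors have norm $\tn\cdot$ at most $T^{-1}$. By (d), $\tilde U_w$ is therefore admissible. In the directions of the range of $P_{T_r}$, the Lipschitz constant of $\nabla h$ is at most $CT_r^{1/2}/\mu\le CT_r^{3/2}$. Hence (a) and (c) give
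\begin{equation}\label{glue}
\|\F(\tilde U_w;p)\|_{L^2(0,T)}\le T^2T_r^{-A}=T^{2-A/3}.
\end{equation}

\smallskip
\emph{Step 2: choice of the parameter.} Call $w$ \emph{resonant} at $p$ if the operator $\Le$ at $\tilde U_w$ has an eigenvalue in $[-T^{-30},T^{-30}]$. Since $|I|=T^{-25}$, Lemma \ref{L3} shows that each word is resonant on a set of measure at most $T^{-2}|I|$. By Markov's inequality, the set of the $p$ at which more than half of the words are resonant has measure at most $2T^{-2}|I|$. We discard the subintervals contained in this set.

Let $I'$ be one of the other subintervals. Choose $p_*\in I'$ at which at least half of the words are not resonant, and keep only these words. Fix one of them. Let $U_*=\tilde U_w(\cdot;p_*)$ and let $\Le_*$ be the corresponding operator. By \eqref{size},
\[
\|\Le_*^{-1}\|_{L^2\to H^1}\le T^{31}.
\]

\smallskip
\emph{Step 3: correction.} Consider complex $Z=P_TZ$ and $p$, with $\|Z\|_{H^1}\le2T^{-2}$ and $|p-p_*|\le2T^{-2}$. Then $\|Z_2(\theta)\|_2\le CT^{-3/2}\le\mu$, so that $\nabla h(\theta,U_*+Z;p)$ is bounded. Hence $\F_T(U_*+Z;p)$ is an analytic function of $(Z,p)$ with values in $L^2$, and it is bounded by $T$. By Cauchy's inequality, on the ball of half the radius its first and second derivatives are bounded by $CT^3$ and $CT^5$.

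For $|p-p_*|\le2T^{-73}$ consider the map
\[
Z\longmapsto Z-\Le_*^{-1}\F_T(U_*+Z;p)
\]
on the ball $\|Z\|_{H^1}\le T^{-38}$. Its Lipschitz constant is at most $CT^{31+5-38}\le1/2$. By \eqref{glue}, its value at $0$ has norm at most $CT^{31+3-73}=CT^{-39}$. So it has a unique fixed point $Z(p)$, which is analytic in $p$, and real for real $p$.

The curve $U_w=U_*+Z(p)$ solves $\F_T(U_w;p)=0$. Cauchy's inequality gives (b) on $I'$, with constants independent of $r$. Moreover, by a Neumann series, the operator $\Le$ at $U_w$ has an inverse of norm at most $2T^{31}$.

Let now $p\in I'$. By admissibility, $\tilde U_w(\cdot;p)-U_*$ has $L^2$ norm at most $CT^{1/2-75}$. By \eqref{red}, \eqref{size} and \eqref{glue}, its $\theta$-derivative has $L^2$ norm at most $T^{-72}$. So it belongs to the ball on which the map is a contraction, and
\[
\sup_\theta|U_w-\tilde U_w|\le CT^{31}\|\F_T(\tilde U_w;p)\|_{L^2}\le T^{34-A/3}.
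\]
By \eqref{interp} we get $\tn{U_w-\tilde U_w}\le T^{-1}$. Together with Step 1 this proves (d), and hence the admissibility of $U_w$. Then (a) follows from Lemma \ref{L4}.

\smallskip
\emph{Step 4: selection.} We apply Lemma \ref{L5} to the maps $U_w(0;p)$ on $I'$. The words which remain satisfy (c), and their number satisfies \eqref{count}.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{T1}]
Divide $[1,2)$ into half open intervals of length $T_0^{-75}$, and apply Lemma \ref{L6} repeatedly. Let $\mathcal P$ be the set of the $p$ which are never discarded. Its complement has measure at most $2\sum_{r\ge1}T_r^{-2}\le Cb^6$.

Fix $p\in\mathcal P$, and let $\W_r$ be the stage of order $r$ on the interval containing $p$. From \eqref{count0} and \eqref{count},
\[
\frac{\log\#\W_r}{T_r}\ge\log M-CT_0^{-1/2}-2\sum_{j\ge0}T_j^{-1/4}\ge\log M-Cb^{1/4}=:h_* .
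\]
Let $\Sigma_r$ be the set of all shifts of bi-infinite concatenations of words of $\W_r$. It is a subshift of entropy at least $h_*$, and $\Sigma_{r+1}\subset\Sigma_r$. Put $\Sigma=\bigcap_r\Sigma_r$.

By subadditivity, at least $e^{lh_*}$ words of length $l$ occur in $\Sigma_r$. For fixed $l$ these finite sets of words decrease with $r$, and by compactness a word which occurs in every $\Sigma_r$ occurs in $\Sigma$. So $h_{\rm top}(\Sigma)\ge h_*$.

Let $w\in\Sigma$. For each $r$, decompose $w$ into words of $\W_r$, and glue the corresponding curves as in Step 1 of Lemma \ref{L6}. Integer shifts of $\theta$ are allowed, because $h$ is $1$-periodic. We obtain curves $U^r=(\xi^r,\zeta^r)$ on $\R$ with
\[
|\xi^r-\xi_w^0|\le\delta,\qquad\|\zeta^r\|_S\le C_*\mu,\qquad\F(U^r;p)\to0\ \text{ in }L^2_{\rm loc}.
\]
Their $\theta$-derivatives are bounded in $L^2_{\rm loc}$, and the embedding $\X^S\subset\X^{S-1}$ is compact. By Ascoli's theorem and interpolation, a subsequence converges locally uniformly in $\theta$, with $\zeta^r$ converging in $\X^{S-1}$. The limit solves \eqref{red} on $\R$ and satisfies the same bounds.

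The corresponding solution $\psi^w$ of \eqref{GP} lies on the level $\K=E$ and satisfies statement i., with $S$ in place of $s$. Statement ii.\ follows from \eqref{time}. Statement iii.\ follows from the bound on $\xi$ and, for the variable $y_{n-1}$, from \eqref{close}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
The union of the orbits $\psi^w$, $w\in\Sigma$, is bounded in $\X^S$, with $S>s$. Its closure in $\X^s$ is therefore compact. It is also invariant, since the flow is continuous on $\X^s$.

The $M$ compact sets $\{\xi_w^0(0):w_0=i\}$ are disjoint, and we take $\delta$ much smaller than their mutual distances. Suppose that $\psi^w$ and $\psi^{w'}$ stay within $\delta'$ of each other in $L^2$ for $0\le t\le Cl/b$. Then their variables $\xi$ and their clocks $\theta$ stay within $C\delta'$. Since $d\xi/d\theta$ is bounded, the two values of $\xi$ at $\theta=j$ are within $C\delta'$, for $0\le j<l$. If $\delta'$ is small, this forces $w_j=w'_j$ for these $j$.

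Thus there are at least $e^{lh_*}$ orbits which are $\delta'$-separated within the time $Cl/b$, and the entropy is at least $b/C$. The last statement follows from the variational principle \cite{KH}.
\end{proof}

\subsection{The horseshoe for three wells}

\begin{proof}[Proof of Theorem \ref{T2}]
Here $\kappa_1=1$, and $\kappa:=\kappa_2$ is small. With $u=y_1-y_2/2$ one has
\[
\K_0=G+\tfrac34y_2^2-\kappa\cos q_2,\qquad G=u^2-\cos q_1 .
\]
The equations of motion give
\[
\dot q_1=2u,\qquad\dot q_2=\tfrac32y_2-u,\qquad\dot G=\kappa\,u\sin q_2 .
\]
Take $E=4$. For $\kappa=0$ the set $u=0$, $q_1=\pi$, $y_2=2$ is a hyperbolic periodic orbit. It has two separatrices, along which
\[
u=\pm\sqrt2\,\operatorname{sech}\sqrt2t,\qquad e^{iq_1/2}=\operatorname{sech}\sqrt2t\pm i\tanh\sqrt2t,\qquad q_2=\phi+3t-q_1/2 ,
\]
with $\phi\in\R$. On them $\dot q_2\ge3-\sqrt2>0$.

By Melnikov's method \cite{HM2}, for small $\kappa$ the distance between the unstable and stable manifolds, measured by $G$, is $\kappa\mathcal M_\pm(\phi)+O(\kappa^2)$ in the $C^1$ sense, where $\mathcal M_\pm=\int u\sin q_2\,dt$. With $\lambda=3/\sqrt2$ we find
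\begin{align*}
\mathcal M_\pm(\phi)&=\pm\operatorname{Im}\Big(e^{i\phi}\int_\R\operatorname{sech}\tau\,(\operatorname{sech}\tau\mp i\tanh\tau)\,e^{i\lambda\tau}d\tau\Big)\\
&=\pm\pi\lambda\Big(\frac1{\sinh(\pi\lambda/2)}\pm\frac1{\cosh(\pi\lambda/2)}\Big)\sin\phi .
\end{align*}
Both functions have a simple zero at $\phi=0$. So, for small $\kappa>0$, the return map to the section $q_2=0$ has a hyperbolic fixed point with two transverse homoclinic points, close to $(u,q_1)=(\pm\sqrt2,0)$.

We now apply the Smale--Birkhoff theorem \cite{KH,Pa}. For $\ell$ large, the orbits which shadow arbitrary concatenations of segments of length $\ell$ of the two homoclinic orbits form a compact hyperbolic set for the $\ell$-th iterate of the return map. This set lies in two small neighborhoods of the homoclinic points, and it is conjugate to the full shift, the symbol being the sign of $u$. It is a horseshoe in the sense of Definition \ref{D1}, and $w_ju\ge1$ at $\theta=j$.

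Finally $|\psi_1|^2-|\psi_2|^2=2\rho u$ by \eqref{yq}. So \eqref{sign} follows from Theorem \ref{T1}.iii.
\end{proof}

\appendix

\section{Proof of Lemma \ref{L1}}

The arguments are standard; compare \cite{Ha} for i., and \cite{YZ,BS} for iii. We give them in order to make the uniformity in $L$ visible.

\smallskip
\emph{Proof of i.} Choose $c>0$ such that the spectrum of $-d^2/dx^2+V_0$ has no point in $(-\beta^2,-\beta^2+2c)$. Take a quadratic partition of unity adapted to the wells, with derivatives $O(1/L)$. The IMS localization formula shows that $H_0\ge\Omega+c$ on a subspace of codimension $n$. So there are at most $n$ eigenvalues below $\Omega+c$.

Let $\hat\varphi_j=\varphi(\cdot-x_j)$. Outside the convex hull of the support of $V_0$ one has $\varphi=c_0e^{-\beta|x|}$, with $c_0>0$. Hence
\[
(H_0-\Omega)\hat\varphi_j=\sum_{i\ne j}V_0(\cdot-x_i)\hat\varphi_j+W(\cdot/L)\hat\varphi_j=O(e^{-\beta L})\quad\text{in }L^2 ,
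\]
and $\langle\hat\varphi_i,\hat\varphi_j\rangle\to0$ for $i\ne j$. So there are exactly $n$ eigenvalues below $\Omega+c$, and $\|\Pi_c\hat\varphi_j\|_1=O(e^{-\beta L})$. The same formula gives
\[
\langle(H_0-\Omega)\hat\varphi_j,\hat\varphi_{j+1}\rangle=-b_0e^{-\beta(L+d_j)}+O(e^{-2\beta L}),\qquad b_0=-c_0\int V_0\varphi\,e^{\beta x}dx>0 ,
\]
while the entries with $|i-j|\ne1$ are $O(e^{-2\beta L})$. Replacing $\hat\varphi_j$ by $\Pi\hat\varphi_j$ changes all the entries by $O(e^{-2\beta L})$. Orthonormalizing, by means of a matrix $1+o(1)$, changes them by $o(b)$.

\smallskip
\emph{Proof of ii.} One has $V>\lambda$ for $|x|\ge CL\lambda^{1/m}$. By Neumann bracketing there are at most $CL\lambda^{1/m}\lambda^{1/2}$ eigenvalues below $\lambda$.

\smallskip
\emph{Proof of iii.} We have $V\ge1$ and $|V^{(j)}|\le C_jV$, uniformly in $L$. Set
\[
|f|_s=\sum_{i+j\le s}\|V^{i/2}\partial^jf\|_{L^2}.
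\]
Leibniz's rule gives $\|f\|_s\le C_s|f|_s$. The converse is clear for $s\le1$. Let $s\ge2$, and let $Q=V^{i/2}\partial^j$ with $i+j=s-1$. The commutator $[H_0,Q]$ is a sum of terms $O(V^{i'/2})\partial^{j'}$ with $i'+j'\le s$. Moving one factor of $Q$ to the other side in the first scalar product below, we get
\[
\|Qf\|_1^2=\langle QH_0f,Qf\rangle+\langle[H_0,Q]f,Qf\rangle\le C\big(|H_0f|_{s-2}+|f|_{s-1}\big)|f|_s .
\]
Thus $|f|_s\le C(|H_0f|_{s-2}+|f|_{s-1})$, and $|f|_s\le C_s\|f\|_s$ by induction.

Next let $c_j=\|V^{(s-j)/2}\partial^jf\|_{L^2}$. An integration by parts gives $c_j^2\le Cc_{j-1}(c_j+c_{j+1})$ for $0<j<s$, and this implies $c_j\le C(c_0+c_s)$. So $\|f\|_s$ is equivalent to $\|f\|_{H^s}+\|V^{s/2}f\|_{L^2}$, uniformly in $L$. The statement now follows from the Sobolev embedding and from Moser's product estimate in $H^s$. \qed

\end{document}
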